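# Future stability of Kasner spacetimes in generalized harmonic gauge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $(3+1)$-dimensional vacuum Kasner spacetimes on $(0,\infty)\times\mathbb R^3$ with exponents close to $(-\frac13,\frac23,\frac23)$ are nonlinearly stable, in the expanding direction, under compactly supported perturbations without symmetry. The perturbed spacetimes are future causally geodesically complete, and they converge to the Kasner metric in a frame boosted along the contracting axis. We use a modified wave map gauge with constraint damping, chosen so that the first order part of the linearized equations is triangular and the components with nonzero boost weight are damped. Global existence then follows from weighted energy estimates on hyperboloids and an ODE analysis at low frequencies.

## 1. Introduction

This paper shows that an open family of Kasner solutions of the Einstein vacuum equations is stable toward the future. After a change of coordinates, the non-flat Kasner metrics $-dt^2+\sum t^{2p_i}dx_i^2$ take the form
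$$g_\kappa=T^{\frac{\kappa^2-1}{2}}(-dT^2+dz^2)+T^{1+\kappa}dy_2^2+T^{1-\kappa}dy_3^2,\qquad |\kappa|<1,$$
with $p_1=\frac{\kappa^2-1}{\kappa^2+3}$ and $p_{2,3}=\frac{2\pm2\kappa}{\kappa^2+3}$. The $z$-direction contracts, and the other two expand. Write $g_\kappa=T^{(\kappa^2-1)/2}\eta$. The vector fields
$$e_\pm=\partial_T\pm\partial_z,\qquad e_A=T^{\nu_A-1}\partial_A\quad(A=2,3),\qquad \nu_{2,3}=\tfrac14(1\mp\kappa)^2,\tag{1.1}$$
form a null frame for $\eta$. The *boost weight* $k$ of a component in this frame is the number of its indices $+$ minus the number of its indices $-$.

**Theorem 1.1** (Main theorem). *There exists $\kappa_0>0$ such that the following holds for all $|\kappa|\le\kappa_0$ and $T_0,R>0$. Let $(\gamma,K)$ be a smooth solution of the vacuum constraint equations on $\mathbb R^3$. Assume that, outside the ball of radius $R$, it equals the data $(\gamma_\kappa,K_\kappa)$ induced by $g_\kappa$ on $\{T=T_0\}$, and that*
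$$\epsilon:=\|\gamma-\gamma_\kappa\|_{H^8}+\|K-K_\kappa\|_{H^7}$$
*is sufficiently small, depending on $T_0$ and $R$. Then there is a smooth Lorentzian metric $g=T^{(\kappa^2-1)/2}(\eta+h)$ on $[T_0,\infty)\times\mathbb R^3$ such that:*

1. *$\mathrm{Ric}(g)=0$, and $g$ induces $(\gamma,K)$ on $\{T=T_0\}$;*
2. *$g$ satisfies the gauge condition $\Upsilon=0$ of Definition 2.1;*
3. *$g$ is future causally geodesically complete, and it is the future maximal globally hyperbolic development of the data;*
4. *with $u=T+R+2-z$ and $v=T+R+2+z$, the tensor $h$ is supported in $\{u,v\ge2\}$, and its boosted components $\hat h_{\alpha\beta}=(v/u)^{k/2}h_{\alpha\beta}$ satisfy*
$$|\hat h|+|ve_+\hat h|+|ue_-\hat h|+\sum_A|\sqrt{uv}\,e_A\hat h|\le C\epsilon\,T^{-1/100}.$$

In a region $|z|\le cT$ with $c<1$ the boost is bounded. There, $h$ and its scale-invariant first derivatives decay in the usual comoving frame. Global existence and decay also hold for the gauge-fixed equations with data violating the constraints (Theorem 3.7). The decay rate is not optimal, and we do not treat exponents far from $(-\frac13,\frac23,\frac23)$.

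In $3+1$ dimensions and without cosmological constant, nonlinear stability is known for three families of vacuum solutions: Minkowski space [CK, LR], the Milne spacetimes [AM], and Kerr black holes [KS, H26]; see the overview in [BFW]. To our knowledge, no future stability theorem without symmetry was known for a non-flat Kasner spacetime. The closest results concern isotropic decelerating backgrounds with matter. Taylor [Ta] treats compactly supported, spherically symmetric perturbations on $\mathbb R^3$ with massless Vlasov matter, and Bernhardt–Fajman–Wyatt [BFW] treat polytropic fluids on $\mathbb T^3$.

Linear modes on Kasner spacetimes are studied in [KUP, P16]; see also [P26] on linear instability. The past stability results of [FRS] require matter, higher dimensions, or symmetry. For the future problem some localization is necessary. On $\mathbb T^3$, arbitrarily small inhomogeneous Gowdy perturbations already change the late time behavior [R04].

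### 1.1. Constraint damping and gauge

Our starting point is an idea of Hintz [H23]. In his proof of the exterior stability of Minkowski space, he adds zeroth order terms, built from the 1-form $r^{-1}dt$, to the wave map gauge condition. He combines this with constraint damping [BFHR, GCHM], and the two modifications make the non-radiative metric components decay faster at null infinity.

We do the same with the 1-form $\mathfrak c=dT/T$. For $\kappa=0$, the rescaled metric $T^{-1}g_0$ is the product of a Lorentzian surface and a flat plane. Working relative to it, in the spirit of Ringström's gauge [R08], removes all first order couplings between null components.

That gauge is not yet good enough: along rays moving toward $z=-\infty$ it allows $h_{++}$ to grow like $T$, so that $\hat h_{++}$ does not decay. A second modification replaces this growth by $T^{-2}$ decay and keeps the first order couplings triangular (Proposition 2.3).

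### 1.2. Energy estimates in a boosted frame

Three heuristic features of the problem explain the norms used below.

- Gravitational waves are blue-shifted along the contracting axis and collect in two beams, $u\sim1$ and $v\sim1$. Their amplitude is $T^{-1/2}$, as for waves in $2+1$ dimensions, and their derivatives are much larger than the background connection. Following the edge-b viewpoint of [H23], we measure both tensors and derivatives in a boosted frame. All nonlinear terms then have bounded coefficients.
- The energy of a beam leaves a memory in $h_{\pm\pm}$, similar to the deficit angle in Huneau's work [Hu]. This forces stronger weights on these components.
- Waves traveling in the $y$-directions gain frequency at the rate $T^{1/4}$. We therefore let higher derivatives grow, and recover decay from Sobolev embedding in $y$.

The energy estimates take place on hyperboloids in the $(T,z)$-plane, as in Klainerman's method [Kl]. They hold modulo an error term away from the beams, which we control by a Fourier transform in space.

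### 1.3. Structure of the paper

In §2 we define the gauge-fixed Einstein operator, compute its linearization at $g_0$, and prove a low frequency estimate. In §§3.1–3.2 we set up the basic energy estimate and the function spaces. The main linear estimate is proved in §3.3, global existence in §3.4, and Theorem 1.1 in §3.5.

## 2. The gauge; calculations on the plane symmetric Kasner spacetime

Greek indices refer to the frame (1.1), so $\eta_{+-}=-2$ and $\eta_{AB}=\delta_{AB}$. Indices $T,z$ denote insertion of $\partial_T,\partial_z$; thus $h_{\pm A}=h_{TA}\pm h_{zA}$. We have $\mathfrak c_\pm=T^{-1}$ and $\mathfrak c_A=0$. Put $\Box=e_+e_--e_2^2-e_3^2$.

**Definition 2.1** (Gauge-fixed Einstein operator). Let $g=T^{(\kappa^2-1)/2}(\eta+h)$, $\tilde g=T^{-1}g$ and $\tilde g_\kappa=T^{-1}g_\kappa$. Let $\Upsilon^{\rm w}_\alpha=\tilde g_{\alpha\delta}\tilde g^{\beta\gamma}(\Gamma(\tilde g)-\Gamma(\tilde g_\kappa))^\delta_{\beta\gamma}$ be the wave map gauge 1-form, and set
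$$\Upsilon_\pm=\Upsilon^{\rm w}_\pm-2\mathfrak c_\mp h_{\pm\pm}-\tfrac12\mathfrak c_\pm h_{+-},\qquad \Upsilon_A=\Upsilon_A^{\rm w}-\tfrac54(\mathfrak c_-h_{+A}+\mathfrak c_+h_{-A}).$$
With $\delta^*_{g_\kappa}$ the symmetric gradient, define
$$P(g)=\mathrm{Ric}(g)-\delta^*_{g_\kappa}\Upsilon-\tfrac12(\mathfrak c\otimes\Upsilon+\Upsilon\otimes\mathfrak c).$$
We write $L_\kappa$ for the linearization of $h\mapsto2P(g)$ at $h=0$.

**Lemma 2.2** (Boost covariance). *We have*
$$2P(g)_{\alpha\beta}=-(\eta+h)^{\gamma\delta}e_\gamma e_\delta h_{\alpha\beta}+N_{\alpha\beta},$$
*where $N_{\alpha\beta}$ is a quadratic form in the first derivatives of $h$ and in $\mathfrak c_\pm$, with coefficients polynomial in $\kappa$, $h$ and $(\eta+h)^{-1}$. Every monomial in $N_{\alpha\beta}$ has the boost weight of $\alpha\beta$, upper indices being counted with the opposite sign. Moreover, $N$ vanishes for $h\equiv0$ and all values of $\mathfrak c_\pm$.*

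*Proof.* The gauge term cancels all second order terms of the Ricci tensor except the displayed one. The remaining terms are computed from the Koszul formula and the rules
$$[e_\pm,e_A]=(\nu_A-1)\mathfrak c_\pm e_A,\qquad e_\alpha T^s=s\,\mathfrak c_\alpha T^s,\qquad e_\alpha\mathfrak c_\beta=-\mathfrak c_\alpha\mathfrak c_\beta;$$
the other commutators vanish. These rules preserve the boost weight and the total number of factors $e$ and $\mathfrak c$. Contractions and the formulas for $\Upsilon$ also respect boost weight. For $h\equiv0$, $N_{\alpha\beta}$ is a multiple of at most one monomial in $\mathfrak c_\pm$, and the coefficient is zero since $P(g_\kappa)=0$. ∎

Call a term $\mathfrak c_\pm e_\gamma f_{\alpha'\beta'}$ or $\mathfrak c_\pm\mathfrak c_{\pm'}f_{\alpha'\beta'}$ in the $\alpha\beta$-component *admissible* if it has the boost weight of $\alpha\beta$. By the lemma, $L_\kappa-\Box$ is a linear combination of admissible terms whose coefficients are polynomials in $\kappa$.

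**Proposition 2.3** (The linearized operator). *For $\kappa=0$,*
$$\begin{aligned}
(L_0h)_{\pm\pm}&=\big(\Box+\tfrac4T\partial_T+\tfrac5{4T^2}\big)h_{\pm\pm}+\tfrac1{2T^2}h_{+-},\\
(L_0h)_{+-}&=\big(\Box+\tfrac1T\partial_T\big)h_{+-}+\tfrac3{2T}(e_-h_{++}+e_+h_{--}),\\
(L_0h)_{zA}&=\big(\Box+\tfrac1T\partial_T-\tfrac9{16T^2}\big)h_{zA}+\tfrac3{4T}e_A(h_{++}-h_{--}),\\
(L_0h)_{TA}&=\big(\Box+\tfrac5{2T}\partial_T-\tfrac7{16T^2}\big)h_{TA}-\tfrac3{2T}\partial_zh_{zA}+\tfrac3{4T}e_A(h_{++}+h_{--}),\\
(L_0h)_{AB}&=\big(\Box+\tfrac1T\partial_T\big)h_{AB}+\tfrac3{2T}(e_Ah_{TB}+e_Bh_{TA})-\tfrac{\delta_{AB}}{8T^2}(5h_{++}+5h_{--}+4h_{+-}).
\end{aligned}$$
*In particular, modulo admissible terms of order zero,*
$$(L_0h)_{\pm A}\equiv\big(\Box+\tfrac5{2T}\partial_T\big)h_{\pm A}\mp\tfrac3{2T}e_\pm h_{zA}+\tfrac3{2T}e_Ah_{\pm\pm}.\tag{2.1}$$

*Proof.* • *The background.* In this proof, $\nabla$ and all contractions refer to the product metric $\tilde g:=\tilde g_0=T^{-3/2}(-dT^2+dz^2)+dy^2$, and $a,b$ are indices on its first factor. Let $\phi=\frac12\log T$ and $n=|d\phi|^2=-\frac14T^{-1/2}$. Then
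$$\nabla_{e_\pm}e_\pm=-\tfrac3{2T}e_\pm,\qquad\nabla_{e_\pm}e_\mp=0,\qquad\nabla_a\nabla_b\phi=\phi_a\phi_b-\tfrac32n\tilde g_{ab},$$
and the first factor has Gauss curvature $-3n$. Put
$$\tilde h=T^{-3/2}h,\qquad H=\tilde h^a{}_a=-h_{+-},\qquad V=\tilde h(\nabla\phi,\cdot)=-\tfrac1{2T}h(\partial_T,\cdot),$$
$$\Upsilon^0=\operatorname{div}\tilde h-\tfrac12d\operatorname{tr}\tilde h+2V,\qquad\mathcal P=-\nabla^\alpha\nabla_\alpha-2\nabla_{\nabla\phi}.$$

• *The Ricci tensor.* We linearize the identity
$$\mathrm{Ric}(e^{2\phi}\tilde g)=\mathrm{Ric}(\tilde g)-2\nabla^2\phi+2d\phi^2-(\nabla^\alpha\nabla_\alpha\phi+2|d\phi|^2)\tilde g.$$
The last bracket vanishes on the background. Twice the linearized Ricci tensor is therefore $S+2\delta^*_{\tilde g}\Upsilon^0+2\langle\Upsilon^0,d\phi\rangle\tilde g$, where
$$S_{\alpha\beta}=\mathcal P\tilde h_{\alpha\beta}+2(\mathscr R\tilde h)_{\alpha\beta}-4\tilde h_{\gamma(\alpha}\nabla_{\beta)}\nabla^\gamma\phi+2\langle\tilde h,\nabla^2\phi\rangle\tilde g_{\alpha\beta}.$$
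Here $\mathscr R\tilde h$ is the curvature term in the linearization of $\mathrm{Ric}(\tilde g)$. Its $ab$, $aA$ and $AB$ blocks are $-6n(\tilde h_{ab}-\frac12H\tilde g_{ab})$, $-\frac32n\tilde h_{aA}$ and $0$. Hence
$$\begin{aligned}S_{ab}&=\mathcal P\tilde h_{ab}-6n(\tilde h_{ab}-\tfrac12H\tilde g_{ab})-4\phi_{(a}V_{b)}+2\langle V,d\phi\rangle\tilde g_{ab},\\
S_{aA}&=\mathcal P\tilde h_{aA}-2\phi_aV_A,\qquad S_{AB}=\mathcal P\tilde h_{AB}+(2\langle V,d\phi\rangle-3nH)\tilde g_{AB}.\end{aligned}$$
In particular $S^a{}_a=\mathcal PH$.

• *The gauge terms.* The linearization of $\Upsilon$ is $\Upsilon^0-E$, with $E_\pm=\frac3{2T}h_{\pm\pm}$ and $E_A=\frac3{2T}h_{TA}$. Since $\mathfrak c=2d\phi$, the two terms subtracted in the definition of $P$ add up to $\delta^*_{\tilde g}\Upsilon+\langle\Upsilon,d\phi\rangle\tilde g$. Thus
$$L_0h=S+2\delta_{\tilde g}^*E+2\langle E,d\phi\rangle\tilde g.$$
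On a component of $\tilde h$ with $j$ slots equal to $e_\pm$ and the others equal to $\partial_A$, and on $H$ with $j=0$, we have
$$T^{-3/2}\mathcal P=\Box+\tfrac1T\partial_T+\tfrac{3j}{2T}e_\mp.$$
Inserting $\tilde h(e_\pm,e_\pm)=T^{-3/2}h_{\pm\pm}$, $\tilde h(e_\pm,\partial_A)=T^{-3/4}h_{\pm A}$ and $\tilde h(\partial_A,\partial_B)=h_{AB}$ gives the stated formulas. ∎

For $\chi\in C_c^\infty(\mathbb R^3)$, let $\chi_T(z,y)=T^{-1-\nu_2-\nu_3}\chi(z/T,\,y_2/T^{\nu_2},\,y_3/T^{\nu_3})$.

**Corollary 2.4** (Low frequencies). *Let $|\kappa|$ be small. Suppose $f$ is smooth, has compact support in space, and vanishes for small $T$. Then*
$$\|\chi_T*f(T)\|_{L^\infty_zL^2_y}\le C_\chi\int_0^T(T'/T)^{1/5}\|L_\kappa f(T')\|_{L^1_zL^2_y}\,dT'.$$

*Proof.* By Proposition 2.3, the exponents $\lambda$ of the spatially constant solutions $T^\lambda$ of $L_0f=0$ are as follows.

| components | exponents |
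|---|---|
| $f_{++}-f_{--}$ | $-\frac12,\ -\frac52$ |
| $f_{++}+f_{--},\ f_{+-}$ | $\frac12,\ 0,\ -\frac32,\ -2$ |
| $f_{zA}$ | $\frac34,\ -\frac34$ |
| $f_{TA}$ | $\frac14,\ -\frac74$ |
| $f_{AB}$ | $0,\ 0$ |

The second row lists the roots of $\lambda^2(\lambda^2+3\lambda+\frac54)-\frac32\lambda$. For small $\kappa$, all exponents have real part less than $\frac45$.

Let $\mathcal F$ be the spatial Fourier transform. Put $\zeta=(T\xi_1,T^{\nu_2}\xi_2,T^{\nu_3}\xi_3)$ and $U=(\langle\zeta\rangle\mathcal Ff,\,T\partial_T\mathcal Ff)$. Then
$$T\partial_TU=\mathsf M(\zeta)U+(0,T^2\mathcal FL_\kappa f),$$
where $\mathsf M(\zeta)$ is the sum of a skew-adjoint matrix and a bounded one. The eigenvalues of $\mathsf M(0)$ are the exponents, and $\mathsf M(\zeta)=\mathsf M(0)+O(|\zeta|)$.

Since $T\partial_T|\zeta|\ge\frac15|\zeta|$, the integral of $|\zeta|\,dT/T$ over $\{|\zeta|\le1\}$ is at most $5$. The part of $(0,T)$ where $|\zeta|\ge1$ has logarithmic length at most $5\log\langle\zeta(T)\rangle$. By Grönwall's inequality, the propagator from $T'$ to $T$ has norm $\lesssim(T/T')^{4/5}\langle\zeta(T)\rangle^C$.

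Now apply Duhamel's formula and multiply by the Schwartz function $(\mathcal F\chi)(\zeta(T))$. Take the $L^2$ norm in $(\xi_2,\xi_3)$ and integrate in $\xi_1$. The last integration contributes a factor $T^{-1}$, which gives the claim. ∎

## 3. Nonlinear stability

### 3.1. Hyperboloidal foliation; basic energy estimate

Let $T_*=T+R+2$, $u=T_*-z$, $v=T_*+z$, and
$$\varrho=e^\sigma=\sqrt{uv},\qquad\theta=\tfrac12\log(v/u),\qquad\Lambda=\cosh\theta,\qquad x=\tanh\theta.$$
Then $T_*=\varrho\Lambda$ and $dT\,dz=\varrho^2d\sigma\,d\theta$. We work in
$$\mathcal D=\{u,v\ge1,\ \varrho\ge\varrho_0=e^{\sigma_0}\},$$
where $\Lambda\le\varrho$ holds.

We require $\mu:=|\kappa|+(R+2)/\varrho_0$ to be smaller than an absolute constant $\mu_0$, which is fixed in the course of the proof. We put $\kappa_0=\mu_0/2$, and choose $\varrho_0\ge T_0+R+3$ large accordingly. Implicit constants in §§3.1–3.3 are absolute.

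The *boosted frame* is
$$X_\pm=\partial_\sigma\pm\partial_\theta=\varrho e^{\pm\theta}e_\pm,\qquad X_A=\varrho e_A=m_A\partial_A,\qquad m_A=\varrho T^{\nu_A-1}.$$
We write $X^{\le j}f$ for the collection of derivatives of $f$ of order at most $j$ along this frame. Note that
$$\partial_\sigma\log m_A=\tfrac14+O(\mu),\qquad\partial_\theta\log m_A=-\tfrac34x+O(\mu).$$
In particular, commutators of frame fields are bounded combinations of frame fields. Put $\nu=0.251$. For $|\nu_A-\frac14|\le5\cdot10^{-4}$ we have
$$\varrho^{0.249}\lesssim m_A\Lambda^{3/4}\lesssim\varrho^\nu\quad\text{on }\mathcal D.\tag{3.1}$$

For a symmetric 2-tensor $f$, put $\hat f_{\alpha\beta}=e^{k\theta}f_{\alpha\beta}$, and define $\hat L_\kappa\hat f=\varrho^2\widehat{L_\kappa f}$.

**Lemma 3.1** (The equation in the boosted frame). *For small $\hat h$, the equation $P(g)=0$ reads*
$$\hat L_\kappa\hat h-q^{\gamma\delta}X_\gamma X_\delta\hat h=Q.\tag{3.2}$$
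*Here the scalar coefficients $q^{\gamma\delta}$ are smooth functions of $\hat h$ vanishing at $\hat h=0$. The term $Q$ is a quadratic form in $X^{\le1}\hat h$ whose coefficients are smooth functions of $\hat h$, $x$ and $T_*/T$.*

*Proof.* Multiply the identity of Lemma 2.2 by $\varrho^2e^{k\theta}$ and distribute this factor according to boost weight. This replaces $h$ by $\hat h$, and $\mathfrak c_\pm$ by
$$\varrho e^{\pm\theta}\mathfrak c_\pm=(1\pm x)T_*/T.\tag{3.3}$$
It replaces derivatives of $h$ by the corresponding $X$-derivatives of $\hat h$, up to lower order terms whose coefficients are polynomials in $x$ and $T_*/T$. Now take the Taylor expansion in $\hat h$. ∎

From now on, $\|\cdot\|$ is the norm of $L^2(d\theta\,dy)$ on a level set of $\sigma$. Put
$$\Box_q=\partial_\sigma^2-\partial_\theta^2-\sum_AX_A^2-q^{\gamma\delta}X_\gamma X_\delta.$$

**Lemma 3.2** (Basic energy estimate). *Suppose $|X^{\le1}q|\le\delta$ with $\delta$ small. Let $W(\sigma,\theta)>0$ satisfy*
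$$-\partial_\sigma\log W=\lambda+O(\mu),\qquad\partial_\theta\log W=\tau(x)+O(\mu),$$
*with $\lambda>0$ constant and $\tau$ bounded. For real $\psi$ with compact support in space, there is an energy $E_W[\psi]\sim\|WX\psi\|^2$ with*
$$\tfrac{d}{d\sigma}E_W[\psi]=\langle W\Box_q\psi,W\partial_\sigma\psi\rangle-\mathsf Q_W[\psi]+O(\mu+\delta)\|WX\psi\|^2,$$
*where*
$$\mathsf Q_W[\psi]=\int W^2\Big(\lambda(\psi_\sigma^2+\psi_\theta^2)+2\tau\psi_\sigma\psi_\theta+(\lambda-\tfrac14)\sum_A(X_A\psi)^2\Big)d\theta\,dy.$$
*If $\lambda>\max(\sup|\tau|,\frac14)$ and $\mu,\delta$ are small, there are $c>0$ and $\mathsf E\sim\|WX^{\le1}\psi\|^2$ with*
$$\tfrac d{d\sigma}\mathsf E+c\,\mathsf E\lesssim\|W\Box_q\psi\|^2.\tag{3.4}$$

*Proof.* For $q=0$, differentiate $\frac12\int W^2(\psi_\sigma^2+\psi_\theta^2+\sum(X_A\psi)^2)$ and integrate by parts. For general $q$, also use
$$(q^{\gamma\delta}X_\gamma X_\delta\psi)\psi_\sigma=X_\gamma(q^{\gamma\delta}X_\delta\psi\,\psi_\sigma)-\tfrac12\partial_\sigma(q^{\gamma\delta}X_\gamma\psi X_\delta\psi)+O(\delta)|X\psi|^2.$$
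Under the condition on $\lambda$, the form $\mathsf Q_W$ is coercive. To obtain (3.4), add a small multiple of $\|W\psi\|^2$, whose derivative is at most $-\lambda\|W\psi\|^2+C\|W\psi_\sigma\|^2$. ∎

### 3.2. Metric perturbations

**Definition 3.3** (Weights and norms). Let $(b_{-2},b_{-1},b_0,b_1,b_2)=(1.06,\,1.08,\,1.08,\,1.45,\,2)$. On components of boost weight $k$, the symbols $w$ and $\ell_A$ denote multiplication by
$$w_k=\varrho^{-1/10}(1+x)^{-b_k/2}(1-x)^{-b_{-k}/2},\qquad\ell_{A,k}=\begin{cases}m_A\Lambda^{1/2},&|k|\le1,\\ m_A\big(\frac{1\mp x}2\big)^{-1/4},&k=\pm2.\end{cases}$$
We set
$$\|\hat f\|_{\mathcal X}=\|wX^{\le2}\hat f\|+\sum_A\|w\ell_AX^{\le1}\partial_A\hat f\|,\qquad\|F\|_{\mathcal Y}=\|wF\|+\|w\partial_\sigma F\|+\sum_A\|w\ell_A\partial_AF\|.$$

For $\theta\le0$ we have $1+x\sim\Lambda^{-2}$. There, $\varrho^{1/10}w_k\sim\Lambda^{b_k}$ and $\varrho^{1/10}w_k\ell_{A,k}/m_A\sim\Lambda^{b'_k}$, with
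$$(b'_{-2},\dots,b'_2)=(1.56,\,1.58,\,1.58,\,1.95,\,2).$$
For $\theta\ge0$ the same holds with $k$ replaced by $-k$. With $w_*=\varrho^{-1/10}\Lambda^{1.06}$, it follows that
$$w_*\lesssim w_k\lesssim\Lambda^{0.94}w_*,\qquad m_A\le\ell_{A,k}\lesssim m_A\Lambda^{1/2},\qquad w_k\ell_{A,k}\gtrsim w_*m_A\Lambda^{1/2}.\tag{3.5}$$

**Lemma 3.4** (Admissible terms). *Let $\mathcal A$ be $\varrho^2$ times an admissible term, written in boosted components. Then, pointwise,*
$$|w\mathcal A\hat f|\lesssim|wX^{\le1}\hat f|\quad\text{if $\mathcal A$ has order }1,\qquad|w\mathcal A\hat f|\lesssim\Lambda^{-1/50}|w\hat f|\quad\text{if $\mathcal A$ has order }0.$$
*The same bounds hold with $w\ell_A$ in place of $w$, and for iterated commutators of $\mathcal A$ with $\partial_\sigma$.*

*Proof.* By symmetry, assume $\theta\le0$. Both sequences $b_k$ and $b'_k$ are nondecreasing, vary by less than $1$, and increase by at least $\frac1{50}$ when $k$ increases by $2$.

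By (3.3), a factor $\mathfrak c_+$ contributes $O(\Lambda^{-2})$, which outweighs any ratio of weights. A factor $\mathfrak c_-$ contributes $O(1)$. A term $\mathfrak c_-e_\gamma$ maps boost weight $k'$ to some $k\le k'$, and a term $\mathfrak c_-^2$ maps $k'$ to $k'-2$. This gives the bounds. Commuting with $\partial_\sigma$ only differentiates $T_*/T$ and $m_A$. ∎

For $J=(j,I)$ with $|J|=j+|I|$, put
$$\Gamma^J=\partial_\sigma^j\partial_y^I,\qquad Z^J=\varrho^{-\nu j}\Gamma^J,\qquad\mathcal N(\sigma)=\sum_{|J|\le4}\|Z^J\hat h\|_{\mathcal X},\qquad\Theta=\varrho^{1/100}\Lambda^{0.94}.$$
Powers of $\varrho$ can be moved through the norms at the cost of constants.

**Lemma 3.5** (Pointwise and product bounds). *Let $\hat h$ be smooth, with compact support in space, and supported in $\{u,v\ge1\}$. Then*
$$\Theta|X^{\le1}Z^J\hat h|\lesssim\mathcal N\qquad(|J|\le2).\tag{3.6}$$
*If $B$ is a differential operator with $y$-independent coefficients and $|J_1|+|J_2|\le4$, then*
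$$\big\|\Theta\,|X^{\le1}Z^{J_1}\hat h|\,|BZ^{J_2}\hat h|\big\|\lesssim\mathcal N\max_{|J|\le4}\|BZ^J\hat h\|.\tag{3.7}$$

*Proof.* Let $f_J=X^{\le1}Z^J\hat h$ and $\ell=(\varrho/\Lambda)^{1/4}\ge1$. For $|J|\le4$ we have $\|w_*f_J\|+\|w_*\partial_\theta f_J\|\lesssim\mathcal N$.

If $J\ne0$, then also $\|w_*\ell f_J\|\lesssim\varrho^{0.001}\mathcal N$. When $Z^J$ contains $\partial_A$, this follows from (3.5) and (3.1). When it contains $\varrho^{-\nu}\partial_\sigma$, it follows from $\ell\le\varrho^\nu$.

The fundamental theorem of calculus in $\theta$ now gives
$$\|w_*f_0\|_{L^\infty_\theta L^2_y}\lesssim\mathcal N,\qquad\|w_*\ell^{1/2}f_J\|_{L^\infty_\theta L^2_y}\lesssim\varrho^{0.001}\mathcal N\quad(1\le|J|\le4).\tag{3.8}$$
On $\mathbb R^2$, splitting the Fourier integral at $|\xi|=r\le1$ shows that
$$\|f\|_{L^\infty}\lesssim r\|f\|_{L^2}+r^{-0.04}\|\partial_yf\|_{H^1}.$$
With $r=\ell^{-1/2}$, we get $w_*\ell^{0.48}|f_J|\lesssim\varrho^{0.001}\mathcal N$ for $|J|\le2$. Since $w_*\ell^{0.48}=\varrho^{0.02}\Lambda^{0.94}$, this proves (3.6), and hence (3.7) for $|J_1|\le2$.

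If $|J_1|\ge3$, then $|J_2|\le1$. In this case use (3.8) for the first factor, and bound the second in $L^2_\theta L^\infty_y$ by means of $H^2(\mathbb R^2)\subset L^\infty$. ∎

### 3.3. Energy estimate for the linearized system

**Proposition 3.6** (Main linear estimate). *Let $\mu$ and $\delta$ be sufficiently small. Suppose $\Lambda^{1/2}|X^{\le1}q|\le\delta$, and put $\mathcal L=\hat L_\kappa-q^{\gamma\delta}X_\gamma X_\delta$. Let $\hat f$ be smooth on $\{\sigma\le\sigma_1\}$, with compact support contained in $\mathcal D$. Then, for $0\le s\le2$ and uniformly in $\sigma_1$,*
$$\sup_{\sigma\le\sigma_1}\varrho^{-s}\|\hat f\|_{\mathcal X}\lesssim\sup_{\sigma\le\sigma_1}\varrho^{-s}\|\mathcal L\hat f\|_{\mathcal Y}.$$

*Proof.* Put $F=\mathcal L\hat f$.

• *Reduction to scalar equations.* We use the ordered list of components
$$f_{\pm\pm};\qquad f_{+-},\ f_{zA};\qquad f_{\pm A};\qquad f_{AB}.$$
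The redundant entry $f_{zA}$ is given the weight $w_z=\varrho^{-1/10}\Lambda^{0.45}$, and $\ell_A=m_A\Lambda^{1/2}$. Since $w_z\sim\min(e^\theta w_1,e^{-\theta}w_{-1})$, weighted bounds for the $\pm A$-components of a tensor imply those for its $zA$-components.

For an entry $f_i$, let $d_i$ be the coefficient of $T^{-1}\partial_T$ in its equation in Proposition 2.3 or (2.1). Put $\psi_i=T^{d_i/2}f_i$ and $W_i=T^{-d_i/2}e^{k\theta}w_k$. For $f_{zA}$, put $W_i=T^{-1/2}w_z$. We have
$$T^{d/2}\big(\partial_T^2+\tfrac dT\partial_T\big)T^{-d/2}=\partial_T^2+\tfrac{d(2-d)}{4T^2},\qquad\varrho^2\Box=\partial_\sigma^2-\partial_\theta^2-\sum_AX_A^2.$$
Hence $\Box_q\psi_i=G_i$, where $G_i$ consists of the following terms, multiplied by the appropriate rescaling factor:

- (a) components of $F$;
- (b) the first order couplings of Proposition 2.3 and (2.1), which involve only earlier entries of the list;
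- (c) admissible terms of order zero;
- (d) admissible terms with coefficients $O(\kappa)$, and terms $O(q)X^{\le1}\psi_i$ from commuting the rescaling through $qXX$.

The terms (b) are bounded by weighted norms of earlier entries. For most of them this is Lemma 3.4. For the term $T^{-1}e_\pm f_{zA}$ in (2.1), use $e^{\pm\theta}\varrho^2T^{-1}e_\pm=(\varrho/T)X_\pm$ and $w_{\pm1}\varrho/T\lesssim w_z$.

Let $(\lambda,\tau)$ and $(\lambda',\tau')$ be the parameters in Lemma 3.2 of the weights $W_i$ and $W_i\ell_A$. Since $\partial_\theta\log(1\pm x)=\pm(1\mp x)$, the functions $\tau,\tau'$ are affine in $x$. Their values are listed below; the entries $f_{--}$ and $f_{-A}$ follow by reflection.

| $f_i$ | $d_i$ | $\lambda$ | $\tau(-1),\ \tau(1)$ | $\lambda'$ | $\tau'(-1),\ \tau'(1)$ |
|---|---|---|---|---|---|
| $f_{++}$ | $4$ | $2.1$ | $2,\ 1.06$ | $1.85$ | $2.75,\ 0.81$ |
| $f_{+-},\ f_{AB}$ | $1$ | $0.6$ | $-0.58,\ 0.58$ | $0.35$ | $-0.33,\ 0.33$ |
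| $f_{zA}$ | $1$ | $0.6$ | $0.05,\ -0.05$ | $0.35$ | $0.3,\ -0.3$ |
| $f_{+A}$ | $5/2$ | $1.35$ | $0.8,\ 0.83$ | $1.1$ | $1.05,\ 0.58$ |

Thus (3.4) applies to all of these weights except $W_i\ell_A$ for $f_{\pm\pm}$.

• *Undifferentiated energy.* Apply (3.4) to each $\psi_i$. Sum with positive coefficients which decrease rapidly along the list, so that the terms (b) are absorbed. The terms (d) are absorbed when $\mu$ and $\delta$ are small. By Lemma 3.4, the terms (c) are absorbed in $\{|\theta|>\theta_1\}$ for a large absolute constant $\theta_1$.

We obtain an energy $\mathsf E_0\sim\|wX^{\le1}\hat f\|^2$ with
$$\tfrac d{d\sigma}\mathsf E_0+c\,\mathsf E_0\lesssim\|F\|_{\mathcal Y}^2+\|1_{|\theta|\le\theta_1}\varrho^{-1/10}\hat f\|^2.\tag{3.9}$$

• *Differentiated energies.* We construct an energy
$$\mathsf E_1\sim\sum_i\Big(\|W_iX^{\le1}\partial_\sigma\psi_i\|^2+\sum_A\|W_i\ell_AX^{\le1}\partial_A\psi_i\|^2\Big).$$
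Together with $\mathsf E_0$, it controls all second derivatives except $\partial_\theta^2\hat f$, and the latter is determined by the equation. Therefore
$$\|\hat f\|^2_{\mathcal X}\lesssim\mathsf E_0+\mathsf E_1+\|F\|_{\mathcal Y}^2.\tag{3.10}$$
The commuted equations are
$$\begin{aligned}\Box_q\partial_A\psi_i&=\partial_AG_i+(\partial_Aq^{\gamma\delta})X_\gamma X_\delta\psi_i,\\
\Box_q\partial_\sigma\psi_i&=\partial_\sigma G_i+\tfrac12\sum_AX_A^2\psi_i+O(\mu+\delta)X^{\le2}\psi_i.\end{aligned}\tag{3.11}$$
Here $\ell_A|\partial_Aq|\lesssim\Lambda^{1/2}|Xq|\le\delta$.

For the entries other than $f_{\pm\pm}$, apply (3.4) first to $\partial_A\psi_i$ with weight $W_i\ell_A$, and then to $\partial_\sigma\psi_i$ with weight $W_i$. Since $m_A\le\ell_A$, the first energy controls the source $X_A^2\psi_i$ in the second estimate.

For $\psi=T^2f_{++}$, with weight $W$, we estimate both derivatives together; $f_{--}$ is symmetric. Put
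$$a_1=\|W\partial_\sigma^2\psi\|,\qquad a_2^2=\sum_A\|WX_A\partial_\sigma\psi\|^2,\qquad a_3=\Big\|W\sum_AX_A^2\psi\Big\|.$$
Integration by parts in $y$ gives $a_3^2=\sum_{A,B}\|WX_AX_B\psi\|^2$. Completing the square in the $\theta$-derivative, with $\lambda=2.1$ and $|\tau|\le2$, we find
$$\mathsf Q_W[\partial_\sigma\psi]\ge0.19\,a_1^2+1.85\,a_2^2.$$
For $x\ge0$ we have $|\tau'|\le1.78<\lambda'$. For $x\le0$ we have $\tau'^2/\lambda'-\lambda'<2.24$ and $(\ell_{A,2}/m_A)^2\le\sqrt2$. Hence
$$\sum_A\mathsf Q_{W\ell_A}[\partial_A\psi]\ge1.6\,a_3^2-3.2\,a_2^2.$$
The source $\frac12\sum X_A^2\psi$ in (3.11) contributes at most $\frac12a_1a_3$ to the energy identity, and
$$\mathsf Q_W[\partial_\sigma\psi]+\tfrac12\sum_A\mathsf Q_{W\ell_A}[\partial_A\psi]-\tfrac12a_1a_3\ \ge\ 0.19\,a_1^2-0.5\,a_1a_3+0.8\,a_3^2+0.25\,a_2^2.$$
The right side is positive definite. Nonnegativity therefore persists if $\lambda$ and $\lambda'$ are both lowered by a small $c>0$. So the left side dominates $c$ times the sum of the energies, and the analogue of (3.4) holds for $E_W[\partial_\sigma\psi]+\frac12\sum_AE_{W\ell_A}[\partial_A\psi]$.

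We sum over the list as before to define $\mathsf E_1$. The derivatives of the terms (b) are bounded by earlier energies and by $\mathsf E_0$. The terms with coefficients $O(\mu+\delta)$ are absorbed using (3.10). For the terms (c), we use $\|w\partial_\sigma\hat f\|^2\lesssim\mathsf E_0$ and
$$\|\Lambda^{-1/50}w\ell_A\partial_A\hat f\|^2\le\delta'\mathsf E_1+C_{\delta'}\mathsf E_0\qquad\text{for any }\delta'>0,$$
which holds because $\ell_A\sim m_A$ for bounded $\theta$. The result is
$$\tfrac d{d\sigma}\mathsf E_1+c\,\mathsf E_1\lesssim\|F\|_{\mathcal Y}^2+\mathsf E_0.$$
Consequently (3.9) also holds for $\mathsf E=\mathsf E_0+c'\mathsf E_1$ when $c'>0$ is small.

• *The error term in $|\theta|\le\theta_1$.* Put
$$M=\sup_{\sigma\le\sigma_1}\varrho^{-s}\mathsf E^{1/2},\qquad\Phi=\sup_{\sigma\le\sigma_1}\varrho^{-s}\|F\|_{\mathcal Y}.$$
By (3.10), we have $\|w\hat L_\kappa\hat f\|\lesssim\varrho^s(\Phi+\delta M)$. Also $e^{-k\theta}\lesssim\varrho^{1/10}w_k$, since $b_k\ge k$.

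Suppose $T_*\le e^{\sigma_1}$. Then all slices $\{T=T'\}$ with $T'\le T$ lie in the domain of $f$, which we extend by zero outside $\mathcal D$. We write the integral in Corollary 2.4 in the variables $(\sigma,\theta)$. On each level set of $\sigma$, the function $1_{T'\le T}(T'/T)^{1/5}$ has bounded $L^2_\theta$ norm, because $T'\sim\varrho\cosh\theta$. The Cauchy–Schwarz inequality gives
$$\|\chi_T*f(T)\|_{L^\infty_zL^2_y}\le C_\chi(\Phi+\delta M)\int_{\varrho\le T_*}\varrho^{s+1/10}d\sigma\le C_\chi T^{s+1/10}(\Phi+\delta M).\tag{3.12}$$

Let $\sigma_2=\sigma_1-1-\log\cosh\theta_1$. For $\sigma'\le\sigma_2$, consider the box $\mathcal K=\{\sigma'-1\le\sigma\le\sigma',\ |\theta|\le\theta_1\}$, on which (3.12) applies.

Choose $\chi$ with integral $1$ and support in a ball of small radius $r$. The norm of $f-\chi_T*f$ in $L^2(\mathcal K;d\sigma\,d\theta\,dy)$ is at most $Cr$ times the norm of $(T\partial_zf,Te_Af)$ on a slightly larger box. There, $T\partial_z$ and $Te_A$ are bounded combinations of the fields $X$. Hence
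$$\|\varrho^{-s-1/10}\hat f\|_{L^2(\mathcal K)}\le CrM+C_r(\Phi+\delta M).$$

Integrating (3.9) for $\mathsf E$ shows that $\varrho^{-s}\mathsf E^{1/2}$ obeys the same bound for $\sigma\le\sigma_2$. The remaining interval $[\sigma_2,\sigma_1]$ has bounded length, and there we use Grönwall's inequality. Thus
$$M\le CrM+C_r(\Phi+\delta M).$$
Taking first $r$ and then $\delta$ small gives $M\lesssim\Phi$. In view of (3.10), this finishes the proof. ∎

### 3.4. Global existence

**Theorem 3.7** (Global existence for the gauge-fixed equation). *Let $|\kappa|\le\kappa_0$. Suppose the Cauchy data $(h,\partial_Th)$ at $T=T_0$ are smooth, supported in the ball of radius $R$, and of sufficiently small size $\epsilon$ in $H^8\times H^7$. Then $P(g)=0$ has a smooth solution on $\{T\ge T_0\}$. It is supported in $\{u,v\ge2\}$ and satisfies*
$$\sup_{\sigma\ge\sigma_0}\mathcal N\le C\epsilon,\qquad|X^{\le1}\hat h|\le C\epsilon\,T^{-1/100},$$
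*where $C$ depends on $T_0$ and $R$.*

*Proof.* • *Local theory.* We use local existence, finite speed of propagation, Cauchy stability, and the $C^2$ continuation criterion for quasilinear wave equations [R09].

For small $\epsilon$, the solution exists for $T_0\le T\le e^2\varrho_0^2$, and its derivatives of order at most $6$ are $O(\epsilon)$. This slab contains $\mathcal D\cap\{\sigma\le\sigma_0+1\}$. We continue the solution using (3.2), with $\sigma$ as time variable. It remains supported in $\{u,v\ge2\}$ and has compact support on each level set of $\sigma$.

Suppose it exists for $\sigma\le\sigma_1$, with $\mathcal N\le\delta_1$ there for a small constant $\delta_1$. By (3.6), Proposition 3.6 applies with $q=q(\hat h)$. We estimate the three terms in
$$\mathcal L\Gamma^J\hat h=\Gamma^JQ+[\hat L_\kappa,\Gamma^J]\hat h-[qXX,\Gamma^J]\hat h,\qquad J=(j,I),\quad|J|\le4.$$
By (3.5), it suffices to apply the operators $Y\in\{1,\ \partial_\sigma,\ m_A\Lambda^{1/2}\partial_A\}$ when estimating the two nonlinear terms in $\mathcal Y$.

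• *Semilinear terms.* The expression $\varrho^{-\nu j}Y\Gamma^JQ$ is a sum of products of at least two factors $X^{\le1}Z^{J'}\hat h$, of total order at most $4$, one of which may carry $Y$. Keep the factor carrying $Y$ (any factor, if none does), and one of highest order among the others. The remaining factors have order at most $2$ and are bounded by (3.6).

Since $w\lesssim\Theta w_*$, we can apply (3.7) with $B=w_*X^{\le1}$ or $B=w_*YX^{\le1}$. By (3.5), the result is
$$\varrho^{-\nu j}\|\Gamma^JQ\|_{\mathcal Y}\lesssim\mathcal N^2.$$

• *Quasilinear terms.* A component of $[qXX,\Gamma^J]\hat h$ is a sum of terms $(\Gamma^{J_1}q)X^{\le2}\Gamma^{J_2}\hat h$, with bounded coefficients, involving the *same* component of $\hat h$ in the last factor. Here $|J_1|+|J_2|\le|J|$ and $j_1+j_2\le j$. If $J_1=0$, then $j_2<j$.

By (3.1), applying $Y$ costs at most $\varrho^\nu$ times one further $Z$-derivative. If $q$ is still undifferentiated afterwards, the factor $\varrho^\nu$ is compensated by $j_2<j$. Otherwise we use
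$$\varrho^\nu|Z^{J'}q|\lesssim\Theta\sum_{|J''|<|J'|}|X^{\le1}Z^{J''}\hat h|\qquad(1\le|J'|\le5).$$
This follows from the chain rule, (3.6), and $\varrho^\nu/m_A\lesssim\varrho^{0.002}\Lambda^{3/4}\le\Theta$.

In both cases we arrive at the left side of (3.7), with $B=wX^{\le2}$ and total order at most $4$. Thus
$$\varrho^{-\nu j}\|[qXX,\Gamma^J]\hat h\|_{\mathcal Y}\lesssim\mathcal N^2.$$

• *Linear terms.* The commutator $[\hat L_\kappa,\Gamma^J]$ consists of operators $X_A^2$, with bounded coefficients, and of terms covered by Lemma 3.4. They act on $\partial_\sigma^{j'}\partial_y^I\hat h$ with $j'<j$. Since $m_A\lesssim\varrho^\nu$, we have $\|X_A^2\hat f\|_{\mathcal Y}\lesssim\varrho^\nu\|\partial_A\hat f\|_{\mathcal X}$. Altogether,
$$\varrho^{-\nu j}\|\mathcal L\Gamma^J\hat h\|_{\mathcal Y}\lesssim\mathcal N^2+\sum_{|J'|\le4,\ j'<j}\|Z^{J'}\hat h\|_{\mathcal X}.$$

• *Closing the estimate.* Multiply $\Gamma^J\hat h$ by a cutoff in $\sigma$ which vanishes near $\sigma_0$ and equals $1$ for $\sigma\ge\sigma_0+1$. This creates errors of size $O(\epsilon)$. Apply Proposition 3.6 with $s=\nu j$, and argue by induction on $j$. We get
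$$\sup_{\sigma\le\sigma_1}\mathcal N\le C\epsilon+C\Big(\sup_{\sigma\le\sigma_1}\mathcal N\Big)^2.$$
For small $\delta_1$, and then small $\epsilon$, this improves the assumed bound to $\mathcal N\le2C\epsilon$.

On bounded $\sigma$-intervals, (3.6) bounds all derivatives of $\hat h$ of order at most $2$ except $\partial_\theta^2\hat h$, and equation (3.2) bounds this one. The solution is therefore global. The decay follows from (3.6), since $\Theta\ge T_*^{1/100}$. ∎

### 3.5. Proof of nonlinear stability

*Proof of Theorem 1.1.* • *Construction of $g$.* At $T=T_0$, set $h_{T\alpha}=0$. The data $(\gamma,K)$ then determine the spatial components of $h$ and $\partial_Th$, and the condition $\Upsilon=0$ determines $\partial_Th_{T\alpha}$. These Cauchy data are supported in the ball of radius $R$ and have size $O(\epsilon)$. Theorem 3.7 gives a global solution satisfying (4).

• *Causal structure.* Where $\min(u,v)<2$, the metric is $g_\kappa$, and $u,v$ are nondecreasing along future causal curves. Hence $\{u,v\ge1\}$ is a future set.

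In its part $\varrho\le\varrho_0$, $T$ is a bounded time function. In $\mathcal D$, $\sigma$ is a time function, and causal curves satisfy $|d\theta/d\sigma|\lesssim1$ and $|dy_A/d\sigma|\lesssim m_A$. It follows that $\{T=T_0\}$ is a Cauchy hypersurface. It also follows that $\sigma\to\infty$ along every future inextendible causal curve which meets $\{u,v\ge1\}$.

• *The Einstein equations.* The constraint equations, together with $P(g)=0$ and $\Upsilon|_{T=T_0}=0$, imply $\partial_T\Upsilon|_{T=T_0}=0$. By the contracted Bianchi identity, $\Upsilon$ solves a homogeneous linear wave equation. Thus $\Upsilon=0$ and $\mathrm{Ric}(g)=0$, which proves (1) and (2).

• *Completeness.* A future inextendible causal geodesic which avoids $\{u,v\ge1\}$ is a geodesic of $g_\kappa$, and so it is future complete.

Any other one eventually lies in $\mathcal D$. There $g$ is $\Xi=T^{(\kappa^2-1)/2}\varrho^2$ times the metric $-d\sigma^2+d\theta^2+\sum m_A^{-2}dy_A^2$, perturbed by a tensor with components $\hat h$ in the frame $X$. We have $\Xi\ge\varrho$, since $1\le T\le\varrho^2$, and $\partial_\sigma\log\Xi=\frac32+O(\mu)$.

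Let $\xi$ be the momentum covector of the geodesic, with $g^{-1}(\xi,\xi)=-\mathsf m^2\le0$, and let $\mathcal E=-\xi(\partial_\sigma)>0$. With $\delta=\sup|X^{\le1}\hat h|$, the mass shell relation and Hamilton's equations give
$$\xi_\theta^2+\sum_Am_A^2\xi(\partial_A)^2+\mathsf m^2\Xi=(1+O(\delta))\mathcal E^2,\qquad\Xi\,\dot\sigma=(1+O(\delta))\mathcal E,$$
$$\Xi\,\dot{\mathcal E}=\tfrac14\sum_Am_A^2\xi(\partial_A)^2+\tfrac34\mathsf m^2\Xi+O(\mu+\delta)\mathcal E^2.$$
Hence $d\log\mathcal E/d\sigma\le\frac45$. The affine parameter thus increases at a rate $\gtrsim\Xi/\mathcal E\gtrsim\varrho^{1/5}$ with respect to $\sigma$, and it is unbounded.

Finally, a proper extension to the future would contain a timelike geodesic leaving our spacetime in finite proper time. This is impossible, and (3) follows. ∎

**Remark 3.8** (Initial data). We indicate why there are many nontrivial data as in Theorem 1.1; this is not used in the proof. The linearized constraints are four constant coefficient equations for twelve functions, so Cramer's rule produces compactly supported solutions, not all of them pure gauge. Place one away from the coordinate planes and add its images under the three coordinate reflections. No nonzero Killing field of $g_\kappa$ is invariant under these reflections. The localized deformation theory of [CS, CD], applied to reflection invariant data, then corrects $\epsilon$ times this solution to an exact one by a compactly supported term of size $O(\epsilon^2)$.
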